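\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsfonts}
\newcommand{\C}{{\mathbb C}}
\newcommand{\BB}{{\mathbb B}}
\newcommand{\Lip}{{\rm Lip}}
\newcommand{\id}{{\rm id}}
\newcommand{\re}{{\rm Re}\,}
\newcommand{\im}{{\rm Im}\,}

\begin{document}

\centerline{\bf Gaussian Decay of Bergman Kernels}
\centerline{\bf on Singular Varieties with Real-Analytic Metrics}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vskip.3in\bigbreak\noindent{\small\bf Abstract.} For a positive line bundle with a real-analytic metric on a projective manifold, the Bergman kernel of the $k$-th power decays like $e^{-ckd^2}$ in the distance $d$ between its two arguments. The known proofs construct an analytic symbol, and they require a smooth variety and strictly positive curvature. We prove the same bound for square integrable top forms on every projective variety, with constants uniform up to an arbitrary singular set. More generally, we prove it for all the semipositive metrics obtained by pulling back under a generically finite map. No asymptotic expansion is used. We construct a Legendre transformation which preserves a Lipschitz stratification, and combine it with complex interpolation of Bergman spaces.

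\bigbreak\noindent AMS Subject Classification: 32A25, 32L10, 32S60, 32U05, 46B70.

\bigbreak\noindent Keywords: Bergman kernel, off-diagonal decay, singular varieties, semipositive line bundles, Lipschitz stratification, complex Legendre duality.

\vskip.3in\bigbreak\noindent{\small\bf\S1. Introduction.} Around 1978 Treves [Tr78] and Tartakoff [Ta80] established analytic hypoellipticity for the $\bar\partial$-Neumann problem at real-analytic strongly pseudoconvex boundary points. In the theory of line bundles the counterpart of their theorem is an estimate for the off-diagonal decay of the Bergman kernel $\Pi_k$ of the $k$-th power of a positive line bundle on a compact complex manifold of dimension $n$.

\bigbreak For a smooth metric, the weighted $L^2$ method of Christ [Ch91] and Delin [Dl98] gives
$$
|\Pi_k(z,\zeta)|\leq Ck^ne^{-c\sqrt k\,d(z,\zeta)},
$$
where $d$ is the K\"ahler distance (see [MM15]). Christ showed that at a fixed distance the exponent $\sqrt k$ can be improved to $\sqrt{k\log k}$, and essentially no further [Ch03, Ch13]. For a real-analytic metric the decay is much faster:
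$$
|\Pi_k(z,\zeta)|\leq Ck^ne^{-ck\,d(z,\zeta)^2}.\leqno(1.1)
$$
Hezari, Lu and Xu [HLX20] obtained Gaussian asymptotics in shrinking neighborhoods of the diagonal. The estimate (1.1) follows from the expansions with exponentially small remainder of Rouby, Sj\"ostrand and V\~u Ng\d{o}c [RSV20] and Deleporte [Dp21]; see also [HX21, Cha21]. The example of projective space shows that the order $kd^2$ cannot be improved.

\bigbreak The problem treated here is whether (1.1) remains true when the variety is singular. After resolution of singularities it becomes a problem on a line bundle whose curvature degenerates. The off-diagonal estimates known to us in such situations are of the weaker kinds $e^{-c\sqrt k}$ and $O(k^{-\infty})$. They cover orbifolds [DLM06], big line bundles when one of the two points stays in the region of positivity [Bm08], semipositive bundles on Riemann surfaces [MS24], and degenerate points of the curvature under a spectral gap hypothesis [Chi26]. Toric metrics are studied by explicit methods in [Ze16]. As far as we know, for general singularities it has been open whether $\Pi_k$ is even $O(e^{-ck})$ between two distinct points of the singular set.

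\bigbreak The proofs of (1.1) do not carry over. They approximate $\Pi_k$ by an analytic symbol times an explicit exponential. The coefficients of the symbol are curvature invariants, which blow up at the singular set, and a general singularity has no model kernel to put in their place. The weighted $L^2$ method does tolerate singularities, but it allows only weights whose gradient is $O(\sqrt k)$, whereas (1.1) calls for a gradient of size $k$.

\bigbreak We will prove (1.1) for arbitrary singularities. A weight with gradient of size $k$ has to be compensated by a deformation of the contour of integration into the complex domain, as in Sj\"ostrand's theory [Sj82]. On a singular variety the deformation must respect the singularities, and in general it can then be expected to be only Lipschitz. We show that a Lipschitz deformation exists and that it suffices. The deformation is a complex Legendre transformation in the sense of Berndtsson, Cordero-Erausquin, Klartag and Rubinstein [BCKR20] (see also [Le20]). Lemma (6.1) below is a weak form, for nonsmooth weights, of their principle that this transformation is a symmetry of the space of K\"ahler metrics.

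\bigbreak\noindent{\small\bf\S2. Statement of Result and Plan of the Proof.}

\bigbreak\noindent(2.1) {\it Setting.} Let $X$ be a compact, reduced and irreducible complex space of dimension $n$. Let $(L,h)$ be a Hermitian holomorphic line bundle on $X$. We assume that in local embeddings of $X$ into $\C^N$ the weights of $h$ are restrictions of real-analytic strictly plurisubharmonic functions. Let $M$ be a connected projective manifold of dimension $n$ and let $\pi:M\to X$ be a surjective holomorphic map. Such a map is generically finite.

\bigbreak Put $F=\pi^*L$ and denote its metric again by $h$. The curvature form $\omega$ of $F$ is semipositive. Let $d$ be the pseudodistance on $M$ defined by the $\omega$-length of paths, and let $B(z,\delta)$ be its open balls. An $(n,0)$-form $u$ with values in $F^k$ defines the measure $|u|^2=i^{n^2}u\wedge\bar u\,h^k$. We write $(u,v)$ and $\|u\|$ for the resulting $L^2$ inner product and norm. Let $\Pi_k$ be the orthogonal projection onto
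$$
{\mathcal H}_k=H^0(M,K_M\otimes F^k),
$$
and let $\Pi_k(z,\zeta)$ be its kernel. Pointwise norms are taken with $h^k$ and any smooth metric of $K_M$.

\bigbreak\noindent(2.2) {\it Main Theorem.} There are constants $C,c>0$ such that for all $k\geq1$, all $z,\zeta\in M$ and all $\delta>0$,
$$
|\Pi_k(z,\zeta)|\leq C\,|\Pi_k(z,z)|^{1/2}\,|\Pi_k(\zeta,\zeta)|^{1/2}\,e^{-ck\,d(z,\zeta)^2},\leqno{\rm(a)}
$$
$$
\big\|{\bf 1}_{B(z,c\delta)}\,\Pi_k\,{\bf 1}_{M\setminus B(z,\delta)}\big\|_{L^2\to L^2}\leq Ce^{-ck\delta^2}.\leqno{\rm(b)}
$$

\bigbreak The mean value inequality on coordinate balls of radius $k^{-1/2}$ gives $|\Pi_k(z,z)|\leq Ck^n$, so (a) contains (1.1). Two special cases are worth stating. If $X$ is any projective variety and $\pi$ is a resolution, then ${\mathcal H}_k$ is the space of square integrable holomorphic $L^k$-valued $n$-forms on the regular part of $X$, and the estimates hold uniformly up to the singular set. If $F$ is a big line bundle on $M$ generated by sections $s_0,\cdots,s_N$, then the theorem applies to the metric $1/\sum|s_j|^2$, however its curvature degenerates.

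\bigbreak\noindent(2.3) {\it Plan of the Proof.} There are five steps.

\medbreak\noindent(1) We construct bump functions of class $C^{1,1}$ whose gradients are tangent to all the strata of $X$ (\S3).

\medbreak\noindent(2) We integrate them to a Legendre transformation preserving the strata. This yields a pair of dual weights $\varphi_+$ and $\varphi_-$ (\S4).

\medbreak\noindent(3) By deforming the contour, we bound $(u,v)$ by the product of the $\varphi_+$-norm of $u$ and the $\varphi_-$-norm of $v$, uniformly in $k$ (\S5).

\medbreak\noindent(4) We show that the original norm dominates the interpolation norm halfway between these two (\S6).

\medbreak\noindent(5) We deduce that the Gram matrix has a bounded inverse in slightly weighted norms, which gives the theorem (\S7).

\medbreak\noindent The last two sections contain remarks on auxiliary line bundles and on the limits of the result.

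\bigbreak\noindent(2.4) {\it Charts.} Near any one of its points, $X$ is a closed analytic subset $V$ of an open set in $\C^N$ which contains a closed ball ${\bf B}$ centered at that point $0$, of radius at most $\frac12$. We trivialize $L$ and write $h=e^{-\varphi}$ and $\varphi(x)=\psi(x,x)$. Here $\psi(x,y)=\overline{\psi(y,x)}$ is holomorphic in $x$ and antiholomorphic in $y$ near ${\bf B}\times{\bf B}$. Calabi's diastasis [Ca53] is
$$
D(x,y)=\varphi(x)+\varphi(y)-2\,\re\psi(x,y).
$$
It vanishes on the diagonal together with its gradient. Put $\epsilon=\frac1{100}$. After a linear change of coordinates and a shrinking of ${\bf B}$, the real Hessian of $D(x,y)-|x-y|^2$ has norm at most $\epsilon$. Gradients are always real Euclidean gradients. We write
$$
H(x,y)=-{\textstyle\frac12}\,\partial_y\nabla_xD(x,y),
$$
where $\partial_y$ is the real differential in $y$. Then $\|H^{-1}-I\|\leq\epsilon$.

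\bigbreak We also choose a holomorphic function $G$ near ${\bf B}$, with $|G|\leq1$, which vanishes at the singular points of $V$ and at the critical values of $\pi$, but on no open subset of $V$. Put $Y=\{G=0\}$. Over $V\setminus Y$ the map $\pi$ is a finite unramified covering.

\bigbreak We fix finitely many charts such that the half-size balls $\frac12{\bf B}$ cover $X$. Let $\delta_0$ be one eighth of the smallest of the radii of the balls ${\bf B}$. Constants $C,c$ depend only on the setting and the charts unless otherwise stated. Euclidean open balls are denoted by $\BB(q,\delta)$. From now on we fix
$$
z_0\in M,\qquad q=\pi(z_0)\in{\textstyle\frac12}{\bf B},\qquad 0<\delta\leq\delta_0,
$$
and we let $U$ be the connected component of $\pi^{-1}(V\cap\BB(q,3\delta))$ containing $z_0$.

\bigbreak\noindent{\small\bf\S3. Bump Functions with Gradients Tangent to the Strata.} In this section $\C^N$ is regarded as ${\mathbb R}^{2N}$.

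\bigbreak\noindent(3.1) {\it Known Results.} We use the following three theorems.

\medbreak\noindent(A) {\it Lipschitz stratification} (Mostowski [Mo85]; Parusi\'nski [Pa94] and [Pa88, Prop.1.5]). There is a filtration ${\bf B}=S^{2N}\supset\cdots\supset S^0\supset S^{-1}=\emptyset$ by compact subanalytic sets such that $S^j\setminus S^{j-1}$ is empty or a smooth $j$-dimensional submanifold. Its connected components are called strata, and $V\cap{\bf B}$ and $Y\cap{\bf B}$ are unions of strata. Let $T_x$ be the tangent space of the stratum through $x$, and call a vector field $\eta$ {\it stratified} if $\eta(x)\in T_x$ wherever it is defined. If $W$ is compact and $S^{j-1}\subset W\subset S^j$, then each stratified Lipschitz vector field $\eta$ on $W$ has a stratified extension to $S^j$ with Lipschitz constant at most $C(\Lip\,\eta+\sup|\eta|)$.

\medbreak\noindent(B) {\it Quasiconvex decomposition} (Kurdyka [Ku92]). A bounded subanalytic set is a finite union of subsets in each of which any two points $x,y$ are joined by an arc of length at most $C|x-y|$.

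\medbreak\noindent(C) {\it Whitney extension} (Glaeser [Gl58]). Let $a$ be a vector field on a closed set $W$ such that $|a(x)-a(y)|\leq b|x-y|$ and $|a(x)\cdot(y-x)|\leq b|x-y|^2$ for $x,y\in W$. Then there is a $C^1$ function on $\C^N$ which vanishes on $W$, whose gradient is $a$ on $W$, and whose gradient has Lipschitz constant at most $Cb$.

\bigbreak Let $P_x$ be the orthogonal projection onto $T_x$ and $P_x^\perp=I-P_x$. For a given $j$ let $\kappa(x)={\rm dist}(x,S^{j-1})$, with $\kappa=1$ if $S^{j-1}$ is empty. Then
$$
\|P_x-P_y\|\leq C\,\frac{|x-y|}{\kappa(x)}\qquad{\rm for}\ x,y\in S^j\setminus S^{j-1}.\leqno(3.2)
$$
To see this, take a unit vector $e\in T_x$ and extend by (A) the field which is $0$ on $S^{j-1}$ and $\kappa(x)e$ at $x$. This gives $\kappa(x)|P_y^\perp e|\leq C|x-y|$. Since $T_x$ and $T_y$ have the same dimension, $\|P_x-P_y\|=\|P_y^\perp P_x\|$.

\bigbreak By (B) we write $S^j\setminus S^{j-1}$ as a finite union of quasiconvex sets $\Sigma_1,\Sigma_2,\cdots$. Integrating (3.2) along an arc in $\Sigma_i$ gives
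$$
|P_x^\perp(y-x)|\leq C\,\frac{|x-y|^2}{\kappa(x)}\qquad{\rm for}\ x,y\in\Sigma_i.\leqno(3.3)
$$

\bigbreak Let $W_0=\overline{\BB(q,\delta)}\cup(\C^N\setminus\BB(q,2\delta))$. We call a map $r:\C^N\to\C^N$ {\it admissible} if $r=\id$ on $W_0$, $\Lip(r-\id)\leq\epsilon$, and $r(S^j)=S^j$ for all $j$. It is then a bi-Lipschitz homeomorphism. For $x\in{\bf B}$ we put $A_x=H(x,r(x))^{-1}$.

\bigbreak\noindent(3.4) {\it Lemma.} For every admissible $r$ there is a $C^1$ function $\sigma\geq0$ on $\C^N$, equal to $\delta^2$ on $\BB(q,\delta)$ and to $0$ outside $\BB(q,2\delta)$, such that $\Lip(\nabla\sigma)\leq C$ and
$$
A_x\nabla\sigma(x)\in T_{r(x)}\qquad{\rm for\ all}\ x\in{\bf B}.\leqno(3.5)
$$
The constant $C$ does not depend on $r$, $q$ or $\delta$.

\bigbreak\noindent{\it Proof.} We first ignore the condition $\sigma\geq0$. Start with a standard bump function having the prescribed values and $\Lip(\nabla\sigma)\leq C$. Its gradient vanishes on $W_0$. We correct it on one set $\Sigma_i$ at a time, in the order of increasing $j$, without changing its value or its gradient on $W_0$. The number of corrections is fixed, so it is enough to perform one of them with uniform constants.

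\bigbreak Suppose then that $\Lip(\nabla\sigma)\leq C$ and that (3.5) holds at the points of ${\bf B}$ in the closed set
$$
W=W_0\cup S^{j-1}\cup\overline{\Sigma_1}\cup\cdots\cup\overline{\Sigma_{i-1}}.
$$
The field $\eta$ on ${\bf B}$ defined by $\eta(r(x))=A_x\nabla\sigma(x)$ is uniformly bounded and Lipschitz, and it is stratified on $S^{j-1}$. Let $\eta'$ be a stratified extension of $\eta|_{S^{j-1}}$ to $S^j$ given by (A), with $\eta'=0$ if $S^{j-1}$ is empty. On $S^j$ we have $|\eta-\eta'|\leq C\kappa$ and $P^\perp\eta=P^\perp(\eta-\eta')$. Moreover $\kappa\circ r$ is comparable to $\kappa$. It follows from (3.2) that
$$
\beta(x)=P_{r(x)}^\perp A_x\nabla\sigma(x)\qquad(x\in S^j)
$$
satisfies $\Lip\,\beta\leq C$ and $|\beta|\leq C\kappa$. It vanishes on $W\cap S^j$.

\bigbreak Let $x\in S^j\setminus S^{j-1}$. Taking limits of secants in the stratum and using $\Lip(r-\id)\leq\epsilon$, we see that every unit vector of $T_x$ is within $\epsilon$ of $T_{r(x)}$. Thus $\|P_{r(x)}-P_x\|\leq\epsilon$, and the operator
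$$
E_x=P_x+P_{r(x)}^\perp A_xP_x^\perp
$$
satisfies $\|E_x-I\|\leq2\epsilon$. By (3.2), $\|E_x-E_y\|\leq C|x-y|/\kappa(x)$. Define $\nu(x)=E_x^{-1}\beta(x)$, and $\nu=0$ on $S^{j-1}$. The bound $|\beta|\leq C\kappa$ cancels the denominator $\kappa$, so that
$$
\Lip\,\nu\leq C,\qquad|\nu|\leq C\kappa\qquad{\rm on}\ S^j.
$$
Since $T_x\cap T_{r(x)}^\perp=0$, the equation $E_x\nu(x)=\beta(x)$ means that $\nu(x)\in T_x^\perp$ and $P_{r(x)}^\perp A_x\nu(x)=\beta(x)$.

\bigbreak We apply (C) on $W\cup\overline{\Sigma_i}$ to the field $a$ which is $0$ on $W$ and $\nu$ on $\overline{\Sigma_i}$. For $x,y\in\Sigma_i$, the inequality (3.3) gives
$$
|\nu(x)\cdot(y-x)|\leq|\nu(x)|\,|P_x^\perp(y-x)|\leq C|x-y|^2,
$$
and this extends to the closure by continuity. For $x\in\overline{\Sigma_i}$ and $y\in W$, both hypotheses of (C) follow from $|\nu(x)|\leq C|x-y|$. If $y\in S^j$ this holds because $\nu(y)=0$. If $y\in W_0$ it holds because $|\nu(x)|\leq C|\nabla\sigma(x)|$ and $\nabla\sigma(y)=0$. Subtracting from $\sigma$ the function given by (C), we obtain (3.5) on $\overline{\Sigma_i}$ as well as on $W\cap{\bf B}$. This completes the induction.

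\bigbreak The final function satisfies $|\nabla\sigma|\leq C\delta$ and $|\sigma|\leq C\delta^2$. Hence $\sigma^2/\delta^2$ has all the required properties, its gradient being a real multiple of $\nabla\sigma$ at each point.

\bigbreak\noindent{\small\bf\S4. A Legendre Transformation Preserving the Strata.}

\bigbreak\noindent(4.1) {\it Proposition.} There is $t_0>0$, independent of $q$ and $\delta$, for which the following objects exist: a $C^1$ function $\rho\geq0$ on $\C^N$, and admissible maps $r_t$ for $0\leq t\leq t_0$, Lipschitz in $(t,x)$ and with $r_0=\id$, such that

\medbreak\noindent(i) $\rho=t_0\delta^2$ on $\BB(q,\delta)$, $\rho=0$ outside $\BB(q,2\delta)$, and $\Lip(\nabla\rho)\leq1$;

\medbreak\noindent(ii) each $r_t$ maps every stratum onto itself;

\medbreak\noindent(iii) the map $r=r_{t_0}$ satisfies $\nabla\rho(x)=\nabla_xD(x,r(x))$ for $x\in{\bf B}$.

\bigbreak\noindent{\it Proof.} The flow of a stratified Lipschitz vector field supported in $\overline{\BB(q,2\delta)}$ preserves every stratum. This follows from the uniqueness of integral curves, by induction on $j$.

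\bigbreak Divide $[0,t_0]$ into $m$ equal intervals $[s_i,s_{i+1}]$, and start from $r_0=\id$ and $\rho_0=0$. Given an admissible $r_{s_i}$, let $\sigma_i$ be the function of Lemma (3.4) for it, and define $\xi_i$ by
$$
\xi_i(r_{s_i}(x))=-{\textstyle\frac12}H(x,r_{s_i}(x))^{-1}\nabla\sigma_i(x),
$$
with $\xi_i=0$ outside ${\bf B}$. This field is stratified, vanishes on $W_0$, and is uniformly bounded and Lipschitz. For $s_i\leq t\leq s_{i+1}$ put
$$
\rho_t=\rho_{s_i}+(t-s_i)\sigma_i,\qquad r_t=\exp((t-s_i)\xi_i)\circ r_{s_i}.
$$
Gronwall's inequality gives $\Lip(r_t-\id)\leq e^{Ct}-1$, and $\Lip(\nabla\rho_t)\leq Ct$. For a small $t_0$ all the maps therefore stay admissible, and $\rho_{t_0}$ satisfies (i).

\bigbreak The expression $\nabla_xD(x,r_t(x))-\nabla\rho_t(x)$ vanishes at $t=0$. On the $i$-th interval its $t$-derivative is
$$
-2H(x,r_t(x))\,\xi_i(r_t(x))-\nabla\sigma_i(x),
$$
which is $0$ at $t=s_i$ and hence $O(1/m)$ throughout. Let $m\to\infty$. By the Arzel\`a--Ascoli theorem, along a subsequence the maps $r_t$, their inverses, and $\rho_{t_0}$ with its gradient converge uniformly. The limits satisfy (i) and (iii). The limit maps preserve the closed sets $S^j$, so they are admissible. Each path $t\mapsto r_t(x)$ stays in one set $S^j\setminus S^{j-1}$, which gives (ii).

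\bigbreak\noindent(4.2) {\it The Dual Weights.} For $y\in{\bf B}$ the function $x\mapsto D(x,y)-\rho(x)$ is convex on ${\bf B}$ by (i). By (iii) it has a critical point at $r^{-1}(y)$. Thus the continuous function
$$
\rho^*(y)=\max_{x\in{\bf B}}\big(\rho(x)-D(x,y)\big)
$$
satisfies $\rho^*(r(x))=\rho(x)-D(x,r(x))$. We have $\rho^*\geq\rho\geq0$, and $\rho^*=0$ outside $\BB(q,2\delta)$. Put
$$
\varphi_+=\varphi-\rho,\qquad\varphi_-=\varphi+\rho^*.
$$
The function $\varphi_+$ is plurisubharmonic, because it differs from the convex function above by a pluriharmonic one. By construction,
$$
\varphi_+(x)+\varphi_-(y)\geq2\,\re\psi(x,y),\quad\hbox{with equality if }y=r(x).\leqno(4.3)
$$
Let $\tilde\rho$ and $\tilde\rho^*$ be the functions on $M$ equal to $\rho\circ\pi$ and $\rho^*\circ\pi$ on $U$ and to $0$ elsewhere. On ${\mathcal H}_k$ we define the norms
$$
\|u\|_+^2=\int_M|u|^2e^{k\tilde\rho},\qquad\|u\|_-^2=\int_M|u|^2e^{-k\tilde\rho^*}.
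$$

\bigbreak\noindent{\small\bf\S5. Deformation of the Contour Across the Singular Set.} The goal of this section is the following estimate.

\bigbreak\noindent(5.1) {\it Proposition.} For all $u,v\in{\mathcal H}_k$ we have $|(u,v)|\leq4^n\|u\|_+\|v\|_-$.

\bigbreak Let $U^\circ=U\setminus\pi^{-1}(Y)$, which has full measure in $U$. The isotopy $r_t$ preserves $V\setminus Y$, so it lifts through the covering $\pi$ to an isotopy $R_t$ of $U^\circ$ with $R_0=\id$. The lift is locally Lipschitz, but its derivatives may blow up along $\pi^{-1}(Y)$, and Stokes' theorem cannot be applied directly. We get around this by analytic continuation of a complex power, a device borrowed from the division of distributions [At70].

\bigbreak For $x\in{\bf B}\setminus Y$ let $\lambda_t(x)$ be the logarithm of $G(x)\overline{G(r_t(x))}$ which is continuous in $t$ and real at $t=0$. Its real part is $\leq0$. In the next lemma, and in the proof of the identity (5.5), the constants may depend on all the data, since they do not enter the final estimate.

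\bigbreak\noindent(5.2) {\it Lemma.} $|\im\lambda_{t_0}|\leq C(1+|\re\lambda_{t_0}|)$ on ${\bf B}\setminus Y$.

\bigbreak\noindent{\it Proof.} The function $\alpha=\im\lambda_{t_0}$ vanishes outside $Q=\overline{\BB(q,2\delta)}$. On $Q\setminus Y$ its local Lipschitz constant is at most the continuous function
$$
\gamma=|\nabla G/G|+2\,|\nabla G/G|\circ r.
$$
Near any point of $Q$ we apply the Weierstrass preparation theorem in $N$ linearly independent directions $e$. On each complex line with direction $e$ and coordinate $w$, it gives $|\partial_eG/G|\leq C+\sum_i|w-a_i|^{-1}$ with a bounded number of roots $a_i$. By Fubini's theorem, and since $r$ is a bi-Lipschitz map of $Q$ onto itself,
$$
\int_{Q\cap\BB(x,\varrho)}\gamma\leq C\varrho^{2N-1}\qquad\hbox{for all }x\hbox{ and }\varrho.\leqno(5.3)
$$
Fix $x\in Q\setminus Y$. Almost every real ray from $x$ misses $Y$ inside $Q$, because $Y$ has real codimension $2$. Integrating along these rays and averaging, we get
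$$
|\alpha(x)|\leq C\int_Q\gamma(y)\,|y-x|^{1-2N}\,dy.
$$
Let $\varrho_0=c\,|G(x)G(r(x))|$ with $c$ small. On $\BB(x,\varrho_0)$ we have $\gamma\leq C/\varrho_0$, so this ball contributes at most $C$. By (5.3) each of the $O(1+\log(1/\varrho_0))$ dyadic shells outside it also contributes at most $C$. This proves the lemma.

\bigbreak\noindent{\it Proof of Proposition (5.1).} On $U$ we use the trivialization of $L$ to regard $u$ and $v$ as ordinary holomorphic $n$-forms. At almost every point $x\in V\cap{\bf B}\setminus Y$ the restriction of $r_t$ to $V$ is differentiable. Its differential maps the tangent space of $V$ at $x$ to the tangent space at $r_t(x)$, and changes lengths by a factor between $\frac12$ and $2$. In unitary bases, the determinant of its complex linear part is therefore at most $2^n$, and its real determinant is at least $4^{-n}$, in absolute value. Since $\pi$ is locally biholomorphic on $U^\circ$, we obtain the inequality of densities
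$$
\big|u\wedge\overline{R_t^*v}\big|\leq4^n\,|u\wedge\bar u|^{1/2}\,\big|R_t^*(v\wedge\bar v)\big|^{1/2}.\leqno(5.4)
$$
In particular the left side is integrable on $U^\circ$. With $R=R_{t_0}$, we claim that
$$
\int_{U^\circ}u\wedge\bar v\;e^{-k\varphi\circ\pi}=\int_{U^\circ}u\wedge\overline{R^*v}\;e^{-k\psi(\pi,\,r\circ\pi)}.\leqno(5.5)
$$

\bigbreak The form
$$
\Xi=u(z)\wedge\overline{v(\zeta)}\;e^{-k\psi(\pi(z),\pi(\zeta))}
$$
is holomorphic of top degree on the product of $U$ with its conjugate manifold. So is its product with any local branch of $(G(\pi(z))\overline{G(\pi(\zeta))})^s$, and such forms are closed. Put ${\mathcal R}(t,z)=(z,R_t(z))$ and $\lambda(t,z)=\lambda_t(\pi(z))$. Then $e^{s\lambda}{\mathcal R}^*\Xi$ is locally the pullback of a closed form by a Lipschitz map on $[0,t_0]\times U^\circ$. Stokes' theorem therefore holds for its product with any compactly supported Lipschitz function.

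\bigbreak Choose $\phi\in C_c^\infty(U)$ equal to $1$ near the compact set $U\cap\pi^{-1}(Q)$. Choose a smooth function $\chi$ equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. We use the cutoff $\phi(z)\chi(|e^\lambda|/\varepsilon)$ with $\varepsilon>0$. On the support of $d\phi$ nothing depends on $t$, so the term containing $d\phi$ vanishes for reasons of degree. On the support of the other term we have $|e^\lambda|\leq2\varepsilon$, and $|G|\geq\varepsilon$ at both $\pi(z)$ and $\pi(R_t(z))$. By the \L ojasiewicz inequality, the inverse of $d\pi$ is bounded by a negative power of $|G\circ\pi|$ in any smooth metric of $M$. The derivatives of ${\mathcal R}$ on this support are thus bounded by a fixed power of $1/\varepsilon$. For large real $s$ the second term tends to $0$ with $\varepsilon$. Consequently the functions
$$
I_t(s)=\int_{\{t\}\times U^\circ}\phi\,e^{s\lambda}\,{\mathcal R}^*\Xi\qquad(t=0,\ t_0)
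$$
agree for all large real $s$.

\bigbreak By Lemma (5.2), $|e^{s\lambda}|\leq e^{C|\im s|}$ for $t=0,t_0$ and for $s$ in the sector $C|\im s|<\re s$. Both functions are therefore holomorphic in this sector, and they agree on all of it. Letting $s$ decrease to $0$ gives $I_0(0)=I_{t_0}(0)$ by dominated convergence. Since $R=\id$ wherever $\phi\neq1$, this is (5.5).

\bigbreak By the case of equality in (4.3),
$$
\big|e^{-k\psi(x,r(x))}\big|=e^{-k\varphi_+(x)/2}\,e^{-k\varphi_-(r(x))/2}.
$$
We insert this and (5.4) into (5.5), apply the Schwarz inequality, and change variables by the injective map $R$. The part of $(u,v)$ coming from $U$ is then at most $4^n$ times the product of the norms $\|u\|_+$ and $\|v\|_-$ taken over $U$. Outside $U$ the three weights coincide, and the proposition follows.

\bigbreak\noindent{\small\bf\S6. Interpolation Between the Dual Weights.} We first join $\varphi_-$ to $\varphi_+$ by a plurisubharmonic family which lies above $\varphi$ at its midpoint. The tool is the cross theorem of Siciak and Zakharyuta [JP11, Chap.5], in the following form. Let $\Omega$ be a bounded pseudoconvex domain and $\Omega'\subset\Omega$ a nonempty open set. Let $\varpi$ be the supremum of the plurisubharmonic functions on $\Omega$ which are $\leq1$ on $\Omega$ and $\leq0$ on $\Omega'$. It is itself plurisubharmonic. Then every function on $(\Omega\times\Omega')\cup(\Omega'\times\Omega)$ which is holomorphic in the first variable and antiholomorphic in the second has a unique extension of the same kind to $\{(a,b):\varpi(a)+\varpi(b)<1\}$.

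\bigbreak\noindent(6.1) {\it Lemma.} There is a plurisubharmonic function $\Theta(\tau,x)$, defined for $\re\tau>-1$ and $x\in{\rm int}\,{\bf B}$ and independent of $\im\tau$, such that
$$
\varphi_+\leq\Theta(\tau,\cdot)\leq\varphi_-,\qquad\Theta(\tau,\cdot)=\varphi_+\ \ {\rm for}\ \re\tau\geq1,\qquad\Theta(0,\cdot)\geq\varphi.
$$

\bigbreak\noindent{\it Proof.} Consider the Hartogs domains
$$
\Omega_\pm=\{(x,w)\in{\rm int}\,{\bf B}\times\C:\ |w|^2e^{\varphi_\pm(x)}<1\}.
$$
The domain $\Omega_+$ is bounded and pseudoconvex, and it contains $\Omega_-$. Let $\varpi$ be the extremal function of this pair. It vanishes on $\Omega_-$, and $\varpi<1$ by the maximum principle. It is invariant under rotation of $w$, hence nondecreasing in $|w|$. Therefore
$$
\{(\tau,x,w):\ \re\tau>-1,\ (x,w)\in\Omega_+,\ 2\varpi(x,w)<1+\re\tau\}
$$
is a pseudoconvex complete Hartogs domain. It has the form $\{|w|^2e^{\Theta(\tau,x)}<1\}$ with $\Theta$ plurisubharmonic, and the first two properties are clear.

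\bigbreak By (4.3), the function $f=1-w\,\overline{w'}\,e^{\psi(x,y)}$ of the pair $((x,w),(y,w'))$ has no zero on $(\Omega_+\times\Omega_-)\cup(\Omega_-\times\Omega_+)$. The cross theorem extends $1/f$, and by uniqueness the product of the extension with $f$ is $1$. Restricting to the diagonal, we find that $|w|^2e^{\varphi(x)}\neq1$ whenever $\varpi(x,w)<\frac12$. So the disk $\{w:|w|^2e^{\Theta(0,x)}<1\}$ misses the circle $|w|^2e^{\varphi(x)}=1$, which means that $\Theta(0,x)\geq\varphi(x)$.

\bigbreak Choose a basis $e_j$ of ${\mathcal H}_k$ which is orthogonal for both norms $\|\cdot\|_\pm$, normalized so that $\|e_j\|_\pm=e^{\pm\mu_j}$ with $\mu_j\geq0$. For $u=\sum u_je_j$ and real $\theta$ put
$$
[u]_\theta^2=\sum_je^{2\theta\mu_j}|u_j|^2.
$$
Thus $[u]_{\pm1}=\|u\|_\pm$.

\bigbreak\noindent(6.2) {\it Proposition.} For all $u\in{\mathcal H}_k$ we have $[u]_0\leq\|u\|$.

\bigbreak\noindent{\it Proof.} Outside $\BB(q,2\delta)$ we have $\Theta=\varphi$. We can thus define a metric $h_\tau$ on $F$ to be $e^{-\Theta(\tau,\pi(\cdot))}$ on $U$ and $h$ elsewhere. It has locally bounded plurisubharmonic weights on $\{\re\tau>-1\}\times M$. Let $N_\tau$ be the $L^2$ norm on ${\mathcal H}_k$ defined by $h_\tau^k$, and let $N_\tau^*$ be the dual norm. They depend continuously on $\tau$, because $\Theta$ is bounded and convex in $\re\tau$. By Lemma (6.1),
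$$
N_\tau\geq\|\cdot\|_-,\qquad N_\tau=\|\cdot\|_+\ \ {\rm for}\ \re\tau=1,\qquad N_0\leq\|\cdot\|.\leqno(6.3)
$$

\bigbreak For every holomorphic family $\ell_\tau$ of nonzero linear functionals on ${\mathcal H}_k$, the function $\log N_\tau^*(\ell_\tau)$ is subharmonic. This is Berndtsson's positivity theorem [Be09]. As our metric is not smooth, we recall its derivation by Guan and Zhou from the optimal $L^2$ extension theorem [Bl13, GZ15] (see also [HPS18, \S14]). That theorem says that, for a disk $\Delta$ with center $\tau_0$ in the half-plane, each $u\in{\mathcal H}_k$ is the value at $\tau_0$ of a holomorphic family $u_\tau\in{\mathcal H}_k$ such that the mean of $N_\tau(u_\tau)^2$ over $\Delta$ is at most $N_{\tau_0}(u)^2$. Take $u$ with $N_{\tau_0}(u)=1$ and $|\ell_{\tau_0}(u)|=N_{\tau_0}^*(\ell_{\tau_0})$. Then $\log N_{\tau_0}^*(\ell_{\tau_0})$ is at most the mean over $\Delta$ of
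$$
\log|\ell_\tau(u_\tau)|\leq\log N_\tau^*(\ell_\tau)+\log N_\tau(u_\tau).
$$
The last term has mean $\leq0$ by Jensen's inequality, which proves the assertion.

\bigbreak Now take $\ell_\tau(u)=\sum_ja_je^{\tau\mu_j}u_j$ with $\sum|a_j|^2=1$. By (6.3), the function $N_\tau^*(\ell_\tau)$ is bounded on the strip $|\re\tau|<1$, equals $1$ on the line $\re\tau=1$, and has upper limit $\leq1$ on the line $\re\tau=-1$. The maximum principle gives $N_0^*(\ell_0)\leq1$. Hence $|\sum a_ju_j|\leq N_0(u)\leq\|u\|$ for every unit vector $(a_j)$.

\bigbreak\noindent{\small\bf\S7. Inversion of the Gram Matrix and Proof of the Main Theorem.} The next argument is a quantitative case of \v Sne\u\i berg's theorem on the stability of invertibility in interpolation scales [Sn74].

\bigbreak\noindent(7.1) {\it Proposition.} There is $\theta\in(0,1)$, depending only on $n$, such that for every $F^k$-valued $(n,0)$-form $g$ in $L^2$ which vanishes on $U$,
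$$
\int_M|\Pi_kg|^2e^{\theta k\tilde\rho}\leq4^{n+1}\|g\|^2.
$$

\bigbreak\noindent{\it Proof.} Identify ${\mathcal H}_k$ with Euclidean space by the basis $e_j$. Let $\Lambda$ be the diagonal matrix with entries $\mu_j$, and let $\Gamma$ be the Hermitian matrix with $(u,v)=\sum_j(\Gamma u)_j\overline{v_j}$. For any matrix $J$, the function $\theta\mapsto\log\|e^{\theta\Lambda}Je^{-\theta\Lambda}\|$ is convex by the three lines theorem.

\bigbreak Proposition (5.1) says that $\|e^\Lambda\Gamma e^{-\Lambda}\|\leq4^n$. The same bound holds for the adjoint $e^{-\Lambda}\Gamma e^\Lambda$, and so for $\Gamma$. Proposition (6.2) says that $\Gamma\geq I$. Therefore $J=I-4^{-n}\Gamma$ satisfies $\|J\|\leq1-4^{-n}$ and $\|e^\Lambda Je^{-\Lambda}\|\leq2$. For a small $\theta=\theta(n)>0$ it follows that
$$
\|e^{\theta\Lambda}Je^{-\theta\Lambda}\|\leq(1-4^{-n})^{1-\theta}\,2^\theta\leq1-{\textstyle\frac12}\,4^{-n}.
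$$
The Neumann series for $\Gamma^{-1}=4^{-n}(I-J)^{-1}$ now gives $[u]_\theta\leq2[\Gamma u]_\theta$ for all $u$.

\bigbreak Let $u=\Pi_kg$. Since $g$ vanishes on the support of $\tilde\rho^*$, we have $|(u,v)|=|(g,v)|\leq\|g\|\,[v]_{-1}$ for $v\in{\mathcal H}_k$. This means that $[\Gamma u]_1\leq\|g\|$, and hence $[u]_\theta\leq2\|g\|$.

\bigbreak Finally, the operator $v\mapsto e^{\tau k\tilde\rho/2}\,e^{-\tau\Lambda}v$ from $({\mathcal H}_k,[\cdot]_0)$ to $L^2$ has norm at most $2^n$ for $\re\tau=0$, and at most $1$ for $\re\tau=1$. The three lines theorem gives $\|e^{\theta k\tilde\rho/2}u\|\leq2^n[u]_\theta$, which completes the proof.

\bigbreak\noindent(7.2) {\it Lemma.} $B(z_0,c\delta)\subset U\cap\pi^{-1}(\BB(q,\delta))$ and $U\subset B(z_0,C\delta)$.

\bigbreak\noindent{\it Proof.} Over the chart, the $\omega$-length of a path is comparable to the Euclidean length of its image under $\pi$. This gives the first inclusion. For the second, embed $M$ real-analytically in a Euclidean space. The sets $\pi^{-1}(V\cap\BB(q,3\delta))$ form a globally subanalytic family with parameters $(q,\delta)$. By Hardt's triviality theorem [Dr98, Chap.9], there is a globally subanalytic family of paths such that any two points in one component of a member are joined within that component by one of these paths. By uniform finiteness, each path consists of a bounded number of $C^1$ pieces on which every real coordinate of its image under $\pi$ is monotone. The image stays in $\BB(q,3\delta)$, so its length is at most $C\delta$.

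\bigbreak\noindent(7.3) {\it Proof of (b).} Let $\delta'$ be the radius in (b), with center $z_0$. We may assume that $\delta'$ is at most the diameter of $(M,d)$. Take $\delta=c_1\delta'$, where the constant $c_1$ is so small that $\delta\leq\delta_0$ and $U\subset B(z_0,\delta')$. By Lemma (7.2), $\tilde\rho=t_0\delta^2$ on $B(z_0,c\delta)$. If $g$ vanishes on $B(z_0,\delta')$, Proposition (7.1) gives
$$
\int_{B(z_0,c\delta)}|\Pi_kg|^2\leq4^{n+1}e^{-\theta t_0k\delta^2}\|g\|^2.
$$
This is (b).

\bigbreak\noindent(7.4) {\it Proof of (a).} We use the standard localization of the Bergman kernel: there are $b$ and $k_0$ such that for $k\geq k_0$, $z_0\in M$ and $u\in{\mathcal H}_k$,
$$
|u(z_0)|^2\leq C\,|\Pi_k(z_0,z_0)|\int_{B(z_0,\,b/\sqrt k)}|u|^2.\leqno(7.5)
$$
To prove it, let $\delta=a/\sqrt k$ with a large constant $a$, and let $k$ be so large that $\delta\leq\delta_0$. Let $\chi$ be a standard cutoff function, equal to $1$ on $\BB(q,\delta)$ and supported in $\BB(q,2\delta)$. Put $\gamma=n\chi\log(|x-q|^2/4\delta^2)$. Pull both functions back to $U$ and extend them by $0$ to $M$. Then $\gamma\leq0$, and $\gamma\geq-C$ on the support of $d\chi$. Also
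$$
i\partial\bar\partial\gamma\geq-C\delta^{-2}\omega,\qquad i\partial\chi\wedge\bar\partial\chi\leq C\delta^{-2}\omega.
$$
For large $a$ the metric $h^ke^{-\gamma}$ has curvature at least $\frac k2\omega$. We apply the $L^2$ existence theorem [De82] on an affine open subset of $M$ on which $\omega>0$. It yields $w$ with $\bar\partial w=\bar\partial\chi\wedge u$ and $\int|w|^2e^{-\gamma}\leq C\int_U|u|^2$. The form $u'=\chi u-w$ extends to an element of ${\mathcal H}_k$ with $\|u'\|^2\leq C\int_U|u|^2$. Near $z_0$ the form $w$ is holomorphic and $e^{-\gamma}$ is not integrable, because $|\pi(z)-q|\leq C|z-z_0|$ in local coordinates. Hence $u'(z_0)=u(z_0)$. Now (7.5) follows from $|u'(z_0)|^2\leq|\Pi_k(z_0,z_0)|\,\|u'\|^2$ and Lemma (7.2).

\bigbreak As long as $k\,d(z,\zeta)^2$ stays bounded, (a) is the Schwarz inequality. So we may assume that $k\geq k_0$ and that $d(z,\zeta)$ exceeds a large constant times $b/\sqrt k$. By (7.5) at $\zeta$ and the Riesz representation theorem, we can write $\Pi_k(\cdot,\zeta)=\Pi_kg$, in a unit frame at $\zeta$, where $g$ vanishes outside $B(\zeta,b/\sqrt k)$ and $\|g\|^2\leq C|\Pi_k(\zeta,\zeta)|$. We apply (7.5) at $z$ to $u=\Pi_kg$, and then (b) with the radius $\frac12d(z,\zeta)$. This gives (a) and completes the proof of the Main Theorem.

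\bigbreak\noindent{\small\bf\S8. Remark on Auxiliary Line Bundles.} Suppose that $\pi$ is finite. Then the Main Theorem also holds for $H^0(M,K_M\otimes E\otimes F^k)$, where $E$ is any holomorphic line bundle on $M$ with a real-analytic metric $h_E$. The choice $E=K_M^{-1}$ gives the ordinary Bergman kernel of $F^k$ with respect to a real-analytic volume form. Two changes in the proof are needed.

\bigbreak First, since $\pi$ is finite, we can decrease $\delta_0$ so that every $U$ lies in one of finitely many coordinate balls on which $E$ is trivial and the weight of $h_E$ has a bounded polarization $\psi_E(z,\zeta)$. We multiply the form $\Xi$ by $e^{-\psi_E}$. Proposition (5.1) then holds with another constant, still independent of $k$, $q$ and $\delta$.

\bigbreak Second, $F$ is ample. So it has a smooth metric $h_1$ such that $h_1^{k_1}h_E$ is positively curved for some $k_1$. For $k>k_1$ we use $h_\tau^{k-k_1}h_1^{k_1}h_E$ in Proposition (6.2), and $h^{k-k_1}h_1^{k_1}h_E$ in the proof of (7.5). These metrics differ from $h_\tau^kh_E$ and $h^kh_E$ by uniformly bounded factors. We thus get $[u]_0\leq C\|u\|$, and the Neumann series argument of \S7 applies with other constants. For bounded $k$ the theorem is trivial.

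\bigbreak\noindent{\small\bf\S9. Remark on General Semipositive Metrics.} Our argument requires the degeneracy of the curvature to come from a holomorphic map. Analyticity and finite type alone do not force decay of order $e^{-ck}$ between distinct points. This is seen from the weight $(\re x)^{2m}$ on $\C$ with $m\geq2$, which underlies the counterexample of Christ and Geller to analytic hypoellipticity [CG92]. In that example the decay is slow along the line $\re x=0$. The pseudodistance also vanishes along that line, so this does not contradict an estimate of the form (a). We do not know whether (a) holds for every real-analytic semipositive metric on a big line bundle. Nor have we treated, for a general singular $X$, the sections of $L^k$ which are square integrable against $\omega^n$; the proof of Proposition (6.2) uses the twist by the canonical bundle.

\bigbreak\noindent{\bf References}

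\medbreak\noindent[At70] M. F. Atiyah, Resolution of singularities and division of distributions. {\it Comm. Pure Appl. Math.} {\bf 23} (1970), 145--150.

\medbreak\noindent[Bm08] R. J. Berman, Determinantal point processes and fermions on complex manifolds: bulk universality. arXiv:0811.3341.

\medbreak\noindent[Be09] B. Berndtsson, Curvature of vector bundles associated to holomorphic fibrations. {\it Ann. of Math.} {\bf 169} (2009), 531--560.

\medbreak\noindent[BCKR20] B. Berndtsson, D. Cordero-Erausquin, B. Klartag and Y. A. Rubinstein, Complex Legendre duality. {\it Amer. J. Math.} {\bf 142} (2020), 323--339.

\medbreak\noindent[Bl13] Z. B\l ocki, Suita conjecture and the Ohsawa--Takegoshi extension theorem. {\it Invent. Math.} {\bf 193} (2013), 149--158.

\medbreak\noindent[Ca53] E. Calabi, Isometric imbedding of complex manifolds. {\it Ann. of Math.} {\bf 58} (1953), 1--23.

\medbreak\noindent[Cha21] L. Charles, Analytic Berezin--Toeplitz operators. {\it Math. Z.} {\bf 299} (2021), 1015--1035.

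\medbreak\noindent[Chi26] Y.-L. Chiang, Bergman kernel asymptotics for semipositive line bundles near curvature-degenerate points. arXiv:2609.24869.

\medbreak\noindent[Ch91] M. Christ, On the $\bar\partial$ equation in weighted $L^2$ norms in $\C^1$. {\it J. Geom. Anal.} {\bf 1} (1991), 193--230.

\medbreak\noindent[Ch03] M. Christ, Slow off-diagonal decay for Szeg\"o kernels associated to smooth Hermitian line bundles. {\it Contemp. Math.} {\bf 320} (2003), 77--89.

\medbreak\noindent[Ch13] M. Christ, Upper bounds for Bergman kernels associated to positive line bundles with smooth Hermitian metrics. arXiv:1308.0062.

\medbreak\noindent[CG92] M. Christ and D. Geller, Counterexamples to analytic hypoellipticity for domains of finite type. {\it Ann. of Math.} {\bf 135} (1992), 551--566.

\medbreak\noindent[DLM06] X. Dai, K. Liu and X. Ma, On the asymptotic expansion of Bergman kernel. {\it J. Diff. Geom.} {\bf 72} (2006), 1--41.

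\medbreak\noindent[Dp21] A. Deleporte, Toeplitz operators with analytic symbols. {\it J. Geom. Anal.} {\bf 31} (2021), 3915--3967.

\medbreak\noindent[Dl98] H. Delin, Pointwise estimates for the weighted Bergman projection kernel in $\C^n$, using a weighted $L^2$ estimate for the $\bar\partial$ equation. {\it Ann. Inst. Fourier} {\bf 48} (1998), 967--997.

\medbreak\noindent[De82] J.-P. Demailly, Estimations $L^2$ pour l'op\'erateur $\bar\partial$ d'un fibr\'e vectoriel holomorphe semi-positif au-dessus d'une vari\'et\'e k\"ahl\'erienne compl\`ete. {\it Ann. Sci. \'Ecole Norm. Sup.} {\bf 15} (1982), 457--511.

\medbreak\noindent[Dr98] L. van den Dries, {\it Tame Topology and O-minimal Structures}. Cambridge University Press, 1998.

\medbreak\noindent[Gl58] G. Glaeser, \'Etude de quelques alg\`ebres tayloriennes. {\it J. Analyse Math.} {\bf 6} (1958), 1--124.

\medbreak\noindent[GZ15] Q. Guan and X. Zhou, A solution of an $L^2$ extension problem with an optimal estimate and applications. {\it Ann. of Math.} {\bf 181} (2015), 1139--1208.

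\medbreak\noindent[HPS18] C. Hacon, M. Popa and C. Schnell, Algebraic fiber spaces over abelian varieties: around a recent theorem by Cao and P\u aun. {\it Contemp. Math.} {\bf 712} (2018), 143--195.

\medbreak\noindent[HLX20] H. Hezari, Z. Lu and H. Xu, Off-diagonal asymptotic properties of Bergman kernels associated to analytic K\"ahler potentials. {\it Int. Math. Res. Not.} (2020), 2241--2286.

\medbreak\noindent[HX21] H. Hezari and H. Xu, On a property of Bergman kernels when the K\"ahler potential is analytic. {\it Pacific J. Math.} {\bf 313} (2021), 413--432.

\medbreak\noindent[JP11] M. Jarnicki and P. Pflug, {\it Separately Analytic Functions}. EMS Tracts in Mathematics {\bf 16}, 2011.

\medbreak\noindent[Ku92] K. Kurdyka, On a subanalytic stratification satisfying a Whitney property with exponent 1. {\it Lecture Notes in Math.} {\bf 1524} (1992), 316--322.

\medbreak\noindent[Le20] L. Lempert, On complex Legendre duality. {\it J. Geom. Anal.} {\bf 30} (2020), 2581--2592.

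\medbreak\noindent[MM15] X. Ma and G. Marinescu, Exponential estimate for the asymptotics of Bergman kernels. {\it Math. Ann.} {\bf 362} (2015), 1327--1347.

\medbreak\noindent[MS24] G. Marinescu and N. Savale, Bochner Laplacian and Bergman kernel expansion of semipositive line bundles on a Riemann surface. {\it Math. Ann.} {\bf 389} (2024), 4083--4124.

\medbreak\noindent[Mo85] T. Mostowski, Lipschitz equisingularity. {\it Dissertationes Math.} {\bf 243} (1985).

\medbreak\noindent[Pa88] A. Parusi\'nski, Lipschitz properties of semi-analytic sets. {\it Ann. Inst. Fourier} {\bf 38} (1988), 189--213.

\medbreak\noindent[Pa94] A. Parusi\'nski, Lipschitz stratification of subanalytic sets. {\it Ann. Sci. \'Ecole Norm. Sup.} {\bf 27} (1994), 661--696.

\medbreak\noindent[RSV20] O. Rouby, J. Sj\"ostrand and S. V\~u Ng\d{o}c, Analytic Bergman operators in the semiclassical limit. {\it Duke Math. J.} {\bf 169} (2020), 3033--3097.

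\medbreak\noindent[Sj82] J. Sj\"ostrand, Singularit\'es analytiques microlocales. {\it Ast\'erisque} {\bf 95} (1982).

\medbreak\noindent[Sn74] I. Ya. \v Sne\u\i berg, Spectral properties of linear operators in interpolation families of Banach spaces. {\it Mat. Issled.} {\bf 9} (1974), 214--229.

\medbreak\noindent[Ta80] D. S. Tartakoff, The local real analyticity of solutions to $\square_b$ and the $\bar\partial$-Neumann problem. {\it Acta Math.} {\bf 145} (1980), 177--204.

\medbreak\noindent[Tr78] F. Treves, Analytic hypo-ellipticity of a class of pseudodifferential operators with double characteristics and applications to the $\bar\partial$-Neumann problem. {\it Comm. Partial Differential Equations} {\bf 3} (1978), 475--642.

\medbreak\noindent[Ze16] S. Zelditch, Off-diagonal decay of toric Bergman kernels. arXiv:1603.08281.

\end{document}
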